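# Common values of φ and σ: squarefree solutions and the true exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $\phi(u)=\sigma(v)$ has infinitely many solutions in squarefree integers with at most four prime factors each. This answers a question of Ford, Luca and Pomerance. The proof gives at least $x/(\log x)^{101}$ common values of $\phi$ and $\sigma$ up to $x$, where the best previous bound was $\exp((\log\log x)^A)$. Combining this with a recent theorem of Hughes, we show that the number of common values is $x/(\log x)^{1+o(1)}$. This was previously known only under a uniform prime $k$-tuples conjecture.

## 1. Introduction

Call $n$ a *common value* if $n=\phi(u)=\sigma(v)$ for some $u,v$. Let $V(x)$ be the number of common values up to $x$.

Erdős conjectured that $V(x)\to\infty$. Ford, Luca and Pomerance [FLP] proved this, with $V(x)\ge\exp((\log\log x)^A)$ for some $A>0$. Garaev [Ga] obtained the same bound for every $A$. As far as I know, this is the best previous lower bound.

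In the other direction, Erdős's count of totients [Er] gives
$$V(x)\le x/(\log x)^{1+o(1)}.\tag{1}$$
Ford and Pollack showed that almost no totient is a value of $\sigma$ [FP2]. They also showed that (1) is sharp if one assumes a uniform quantitative prime $k$-tuples conjecture [FP1]. The conjectured count of twin primes alone gives $V(x)\gg x/(\log x)^2$.

Problem 2 of [FLP, §5] asks for the size of $V(x)$. Problem 3 asks whether $\phi(u)=\sigma(v)$ has infinitely many solutions with $u$ and $v$ squarefree.

**Theorem 1.**

(i) *The equation $\phi(u)=\sigma(v)$ has infinitely many solutions in which $u$ and $v$ are squarefree and have at most four prime factors each.*

(ii) *For all large $x$, at least $x/(\log x)^{101}$ integers in $(2^{-25}x,x]$ have the form $\phi(u)=\sigma(v)$, where each of $u,v$ is a product of twelve distinct primes from $(x^{1/13},x]$.*

Part (i) settles Problem 3. With "one" in place of "four" it would be the twin prime conjecture.

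**Theorem 2.** *As $x\to\infty$, we have $V(x)=x/(\log x)^{1+o(1)}$.*

This determines the exponent in Problem 2, though not the exact order of magnitude.

Theorem 1 uses only long-published results. Theorem 2 uses Theorem 1 and one theorem from a preprint of Hughes [Hu], stated as (H) below. That preprint has not been refereed. Its author reports a Lean verification of the theorem from standard results in the literature.

### The method

Akbary and Hambrook [AH] exploit the following fact. If a modulus has no small prime factor, then all its nonprincipal characters have large conductor. So the large sieve alone gives a Bombieri–Vinogradov estimate, without the Siegel–Walfisz theorem. They use this to obtain explicit constants. We use it to sieve the numbers $Wmn\pm1$ when $m$ and $n$ run over *arbitrary* sets, for which a Siegel–Walfisz property may be false.

Join $m$ and $n$ by a red edge if $Wmn+1$ is prime, and by a blue edge if $Wmn-1$ is prime. A cycle with alternating colours gives an identity $\prod(p_i-1)=\prod(q_i+1)$. Both graphs are nearly regular, and the sieve shows that neither has much more than four times its expected density between two large sets. A spectral argument then forces short alternating cycles.

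Several other ideas are borrowed.

- The modulus $W$ and the passage to a bounded model follow Green and Tao [GT].
- The expansion of Selberg's sieve in Ramanujan sums follows Ramaré and Ruzsa [RR].
- Using a sieve constant to control products of shifted primes is in the spirit of Elliott [El].
- In §6, the choice of integers is guided by the work of Maier–Pomerance [MP] and Ford [Fo] on totients. Absorbing a smooth factor by prime powers is a device from [FLP].

## 2. Quoted results

Throughout, $\nu\in\{1,-1\}$. We use the Bombieri–Vinogradov theorem, the fundamental lemma of the sieve, the Hardy–Ramanujan theorem, and the following four results.

**(LS) The large sieve** (see [AH, §6]). For complex $\alpha_m$ supported on $M$ consecutive integers,
$$\sum_{r\le R}\ \sideset{}{^*}\sum_{\chi \bmod r}\Big|\sum_m\alpha_m\chi(m)\Big|^2\le (M+R^2)\sum_m|\alpha_m|^2,$$
where the star restricts the sum to primitive characters.

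**(S) The upper bound sieve** (a case of [HR, Theorem 2.2]). Let $a_1,\dots,a_r$ be distinct positive integers, put $E=\prod a_i\prod_{i<j}|a_i-a_j|$, and let $2\le z\le X$. The number of $n\le X$ with no prime factor below $z$, and with every $a_in+\nu$ prime, is
$$\ll_r \Big(\frac E{\phi(E)}\Big)^r\frac{X}{(\log X)^r\log z}.$$

**(BFI)** [BFI, Main Theorem]. There is an absolute constant $B$ such that, for $X\ge Y\ge3$ and $Q^2\le XY$,
$$\sum_{Q\le q<2Q}\Big|\psi(X;q,\nu)-\frac X{\phi(q)}\Big|\ll X\Big(\frac{\log Y}{\log X}\Big)^2(\log\log X)^B .$$

**(H)** [Hu, Theorem 12, with $c=2$, $\vartheta=1/5$, $\xi=1$ and the first $K_0$ bands]. Fix $0<\lambda<1/5$ and $A>0$. There are constants $K_0,B$ with the following property. Put $L=\log X$. Let $\mathcal A$ be the set of products $p_1\cdots p_{K_0}$ of primes with $16^{i-1}L^\lambda<\log p_i\le2\cdot16^{i-1}L^\lambda$. Let $\Lambda^\flat(n)=\prod_{p\le L^B}\frac p{p-1}1_{p\nmid n}$. Then
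$$\sum_h\Big|\sum_{\substack{a\in\mathcal A\\X<ah+\nu\le2X}}(\Lambda-\Lambda^\flat)(ah+\nu)\Big|\ll XL^{-A}.$$

We use (H) only in Lemma 7.

## 3. The two graphs

Let $w=w(x)$ tend to infinity sufficiently slowly, and put $W=\prod_{p\le w}p$. In particular we assume $W\le\log\log x$. Put
$$M=\big\lfloor\tfrac12(x/W^{12})^{1/24}\big\rfloor,\qquad \mathcal I=(M,2M]\cap\mathbb Z .$$

Give $\mathcal I$ the uniform probability measure. A kernel $F$ on $\mathcal I^2$ acts by $Ff(m)=\mathbb E_nF(m,n)f(n)$, and $\operatorname{tr}F=\mathbb E_mF(m,m)$. Products and powers of kernels are operator products. We write $\|F\|$ for the operator norm on $L^2$, and $\|\cdot\|_p$ for the $L^p$ norm of a function or kernel. Thus $\|F\|_2$ is the Hilbert–Schmidt norm.

Define
$$F^0_\nu(m,n)=\frac{\phi(W)}W\log(Wmn+\nu)\,1_{Wmn+\nu\text{ prime}}.$$
Let $F_\nu$ be obtained from $F^0_\nu$ by setting to zero the rows and columns of those $m$ with $\Omega(m)>1.001\log\log M$. There are $o(M)$ such $m$. Put $K=4.1$.

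**Lemma 3.** *The symmetric nonnegative kernel $F=F_\nu$ satisfies:*

(a) $\|F1-1\|_1=o(1)$;

(b) $\|F^2\|_4\ll1$;

(c) $\langle F1_S,1_T\rangle\le K|S||T|/M^2+o(1)$, *uniformly for $S,T\subseteq\mathcal I$.*

*Proof.* (a) First keep $w$ fixed. For each fixed $t\in[1,4]$, (BFI) with $X=tWM^2$ and $Y=4W$ gives
$$\mathbb E_m\Big|\vartheta(tWM^2;Wm,\nu)-\frac{tWM^2}{\phi(Wm)}\Big|=o(M).$$
Here we have removed proper prime powers, which contribute $M^{o(1)}$ by the divisor bound.

Both terms inside the absolute value increase with $t$. Using an arbitrarily fine finite grid, we may therefore put a supremum over $t\in[1,4]$ inside the expectation. Taking $t=m/M$ and $t=2m/M$ gives
$$\mathbb E_m\Big|F_\nu^01(m)-\prod_{p\mid m,\ p>w}\frac p{p-1}\Big|=o(1).$$
The product is at least $1$, and its mean is at most $1+\sum_{d>w}2/(d\phi(d))=1+O(1/w)$. So $\|F_\nu^01-1\|_1=o(1)$ if $w\to\infty$ slowly enough. It follows that the deleted rows and columns have total $L^1$ norm $o(1)$, which proves (a).

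(b) Put $f(n)=n/\phi(n)$. For $m\ne m'$, apply (S) with $z=2$ to the forms $Wmn+\nu$ and $Wm'n+\nu$. This gives
$$F^2(m,m')\ll \big(f(m)f(m')f(|m-m'|)\big)^2 .$$
Every fixed power of $f$ has bounded mean, so Hölder's inequality bounds the off-diagonal part. The diagonal has measure $1/M$, and there $F^2\ll(\log M)^2$.

(c) Let $D=M^{0.49}$, and let $\mathcal D$ be the set of squarefree $d\le D$ coprime to $W$. With $c_d$ the Ramanujan sum, put
$$\Gamma=\sum_{d\in\mathcal D}\frac1{\phi(d)},\qquad 
\beta(N)=\frac1\Gamma\Big(\sum_{d\in\mathcal D}\frac{\mu(d)}{\phi(d)}c_d(N)\Big)^2 .$$
We have the standard bound $\Gamma\ge(\phi(W)/W)\log D$, and $\beta(N)=\Gamma$ for primes $N>D$. Since $2/0.49<K$,
$$F(m,n)\le K\beta(Wmn+\nu).\tag2$$

Expand the square using $c_p^2=(p-1)+(p-2)c_p$. This gives $\beta=\sum_sb_sc_s$, where $s\le D^2$ is squarefree and coprime to $W$. A contribution to $b_s$ comes from $d_1=gs_0s_1$ and $d_2=gs_0s_2$, with $s=s_0s_1s_2$ and $g\in\mathcal D$. It has absolute value at most $1/(\Gamma\phi(g)\phi(s))$. For $s=1$ it equals $1/(\Gamma\phi(g))$. Hence
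$$b_1=1,\qquad |b_s|\le3^{\omega(s)}/\phi(s).$$
By (2), it suffices to show that
$$\Sigma:=M^{-2}\sum_{s>1}b_s\sum_{m\in S,\ n\in T}c_s(Wmn+\nu)=o(1).$$

For squarefree $s$ and any integer $N$,
$$c_s(N+\nu)=\frac1{\phi(s)}\sum_{rt=s}r\,\mu(t)\,c_t(N)\sideset{}{^*}\sum_{\chi\bmod r}\chi(-\nu N).$$
By multiplicativity it is enough to check this for prime $s$, where it follows from orthogonality. Also, for squarefree $t$ coprime to $W$,
$$c_t(Wmn)=\sum_{ee'\mid t}ee'\,\mu\Big(\frac t{ee'}\Big)1_{(m,ee')=e}\,1_{e'\mid n}.$$
For fixed $e,e'$, Cauchy's inequality and (LS) give
$$\sum_{R\le r<2R}\ \sideset{}{^*}\sum_{\chi\bmod r}
\Big|\sum_{\substack{m\in S\\(m,ee')=e}}\chi(m)\Big|\,
\Big|\sum_{\substack{n\in T\\e'\mid n}}\chi(n)\Big|
\ll\frac{(M+R^2)M}{\sqrt{ee'}} .$$
We have $|b_{rt}|\,r/\phi(rt)\ll r^{-0.99}t^{-1.99}$ and $\sum_{ee'\mid t}\sqrt{ee'}\ll t^{0.59}$. So a given $t$, together with the range $R\le r<2R$, contributes to $\Sigma$
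$$\ll(1+R^2/M)\,R^{-0.99}\,t^{-1.4}.$$

Now we use the observation from [AH]. Since $rt>1$ has no prime factor up to $w$, either $r>w$ or $t>w$. Summing over $t$ and over dyadic $R\le M^{0.98}$ gives $\Sigma\ll w^{-0.4}+M^{-0.01}=o(1)$. ∎

## 4. Alternating cycles

**Lemma 4.** *For $F=F_\nu$ there is a symmetric kernel $G=G_\nu$ with*
$$0\le G\le K,\qquad G1\le1,\qquad\|G1-1\|_2=o(1),\qquad\|F-G\|=o(1).$$
*In particular $\|G\|\le1$ and $\|G\|_2^2\le K$.*

*Proof.* Fix $\tau>0$. The eigenvalues of $F$ satisfy $\sum\lambda_i^4=\|F^2\|_2^2\ll1$. So $O(\tau^{-4})$ of them have $|\lambda_i|>\tau$. Let $u_i$ be corresponding real orthonormal eigenfunctions. From $u_i=\lambda_i^{-2}F^2u_i$ we get $|u_i(m)|\le\tau^{-2}\|F^2(m,\cdot)\|_2$. Lemma 3(b) then gives $\|u_i\|_4\ll\tau^{-2}$.

Truncate and round the values of these $u_i$. This partitions $\mathcal I$ into $O_\tau(1)$ cells so that each $u_i$ is within $\tau^5$, in $L^2$, of a function constant on cells. Discard the cells of measure less than $\eta$. By the $L^4$ bound, if $\eta=\eta(\tau)$ is small enough, each $u_i$ has $L^2$ norm at most $\tau^5$ on their union.

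Let $\Pi$ be the orthogonal projection onto the span of the indicators of the remaining cells. Then $\|u_i-\Pi u_i\|_2\le2\tau^5$. The spectral decomposition of $F$ gives $\|F-\Pi F\Pi\|\ll\tau$. By Lemma 3(c), the kernel $\Pi F\Pi$ takes values in $[0,K+o(1)]$.

Let $\tau\to0$ slowly and rescale by $1-o(1)$. We obtain a symmetric $G$ with $0\le G\le K$ and $\|F-G\|=o(1)$. By Lemma 3(a), $\|G1-1\|_1=o(1)$.

Choose $\delta\to0$ so slowly that $G1>1+\delta$ at only $o(M)$ points. Set the corresponding rows and columns to zero, and divide by $1+\delta$. This changes $G$ by $o(1)$ in $L^2$, and now $G1\le1$. Since $G1$ is bounded, $\|G1-1\|_2=o(1)$. Finally, $\|G\|\le1$ by Schur's test, and $\|G\|_2^2\le K\,\mathbb EG\le K$. ∎

**Lemma 5.** *Let $P(\zeta)=\zeta+\frac98\zeta^2+\frac12\zeta^3+\frac12\zeta^4$. Then $\operatorname{Re}P(\zeta)\ge-|\zeta|$ for $|\zeta|\le1$.*

*Proof.* Write $\zeta=re^{i\alpha}$ and $c=\cos\alpha$. Expanding gives
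$$\operatorname{Re}P(\zeta)+r=r\sum_{j=0}^3\binom3jr^j(1-r)^{3-j}B_j,$$
where
$$\begin{aligned}
B_0&=1+c,\\
B_1&=1+c+\tfrac38\cos2\alpha=\tfrac58+c+\tfrac34c^2,\\
B_2&=1+c+\tfrac34\cos2\alpha+\tfrac16\cos3\alpha=\tfrac14+\tfrac12c+\tfrac32c^2+\tfrac23c^3\ge\tfrac14+\tfrac12c+\tfrac56c^2,\\
B_3&=1+\operatorname{Re}P(e^{i\alpha})=\tfrac18+\tfrac1{16}\big|2+e^{i\alpha}+2e^{2i\alpha}+e^{3i\alpha}+2e^{4i\alpha}\big|^2 .
\end{aligned}$$
The two quadratics have negative discriminant, so every $B_j$ is nonnegative. ∎

**Proposition 6.** *For all large $x$ there is $k\in\{3,4\}$ with $\operatorname{tr}(F_+F_-)^k\gg1$.*

*Proof.* Put $t_k=\operatorname{tr}(G_+G_-)^k\ge0$. The operators $F_\pm$ and $G_\pm$ are bounded in the Schatten 4-norm. For $k=3,4$, replace the factors of $(F_+F_-)^k$ by those of $(G_+G_-)^k$ one at a time. Each error term has one factor of operator norm $o(1)$ and at least five other factors. Hölder's inequality for Schatten norms gives
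$$\operatorname{tr}(F_+F_-)^k=t_k+o(1)\qquad(k=3,4).$$
So it suffices to prove $\max(t_3,t_4)\gg1$.

Let $J$ be the projection onto the constants, and put $G'_\pm=(I-J)G_\pm(I-J)$. By Lemma 4,
$$\|G_\pm-J-G'_\pm\|_2=o(1),\qquad\|G'_\pm\|\le1,\qquad\|G'_\pm\|_2^2\le K-1+o(1).$$
Let $\zeta_j$ be the eigenvalues of $G'_+G'_-$. Then $|\zeta_j|\le1$, and Weyl's inequality gives
$$\sum_j|\zeta_j|\le\|G'_+\|_2\|G'_-\|_2\le K-1+o(1).$$
Also $t_k=1+\sum_j\zeta_j^k+o(1)$ for $1\le k\le4$. By Lemma 5,
$$t_1+\tfrac98t_2+\tfrac12t_3+\tfrac12t_4\ge\tfrac{25}8-(K-1)-o(1)=\tfrac1{40}-o(1).$$

It remains to bound $t_4$ below in terms of $t_1$ and $t_2$. Every real symmetric kernel $S$ satisfies $\operatorname{tr}S^{2j}\ge(\mathbb ES)^{2j}$.

First take the pointwise minimum $S=\min(G_+,G_-)$. Then $t_1\le K\,\mathbb ES$, so $t_4\ge\operatorname{tr}S^8\ge(t_1/K)^8$.

Next put $T=G_+G_-$, whose values lie in $[0,K]$, and take $S(m,n)=\min(T(m,n),T(n,m))$. Then $t_2\le K\,\mathbb ES$, so $t_4\ge\operatorname{tr}S^4\ge(t_2/K)^4$. ∎

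**Proof of Theorem 1.** Take $k$ from Proposition 6. Since $F_\pm\ll\log x$, there are $\gg(M/\log x)^{2k}$ tuples $(m_1,\dots,m_{2k})\in\mathcal I^{2k}$ such that every $\Omega(m_j)\le1.001\log\log M$ and all the numbers
$$p_i=Wm_{2i-1}m_{2i}+1,\qquad q_i=Wm_{2i}m_{2i+1}-1\qquad(1\le i\le k)$$
are prime. Here $m_{2k+1}=m_1$.

An equality $p_i=p_j$ or $q_i=q_j$ with $i\ne j$ determines one variable from the others. So it occurs for only $O(M^{2k-1})$ tuples. Every other tuple gives
$$\phi(p_1\cdots p_k)=W^km_1\cdots m_{2k}=\sigma(q_1\cdots q_k).$$
Letting $x\to\infty$ proves (i).

For (ii), take $12/k$ such tuples at once. There are $\gg(M/\log x)^{24}$ choices, and only $O(M^{23})$ of them repeat a $p_i$ or a $q_i$. Each remaining choice gives a common value
$$W^{12}m_1\cdots m_{24}\in(2^{-25}x,x],$$
with twelve distinct primes of size $\asymp x^{1/12}$ on each side. A given value arises from at most
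$$24^{\Omega(m_1\cdots m_{24})}\le24^{24.024\log\log M}\le(\log x)^{76.4}$$
choices. Since $M^{24}\gg x/(\log\log x)^{12}$, part (ii) follows. ∎

## 5. Descending chains

From now on, fix a small $\kappa\in(0,1/20]$. Constants in $O(\kappa)$ are absolute. Other implied constants may depend on $\kappa$.

The *weight* of a set $\mathcal R$ of $j$-tuples of positive integers is
$$\operatorname{wt}\mathcal R=\sum_{\mathbf a\in\mathcal R}\frac1{a_1\cdots a_j}.$$
If $\mathcal R\subseteq[1,y]^j$ with $y\ge3$, then
$$\operatorname{wt}\{a_1\cdots a_j:\mathbf a\in\mathcal R\}\ge\frac{(\operatorname{wt}\mathcal R)^2}{(2\log y)^{j^2}}.\tag3$$
To see this, let $r(s)$ count the tuples with product $s$. Two tuples with the same product are the row products and the column products of a $j\times j$ matrix of positive integers at most $y$. Hence $\sum_sr(s)^2/s\le(1+\log y)^{j^2}$, and Cauchy's inequality gives (3).

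For $h\ge3$ define
$$\mathcal N_\nu(h)=\{a:\ (\log h)^{\kappa/2}\le\log a\le(\log h)^\kappa,\ \ ah+\nu\text{ prime}\}.$$
Let $\mathcal E$ be the set of $h\ge3$ such that $\operatorname{wt}\mathcal N_\nu(h)<(\log h)^{-1-\kappa}$ for at least one sign $\nu$.

**Lemma 7.** *For every $A>0$ and $t\ge3$, we have $\operatorname{wt}(\mathcal E\cap[t,\infty))\ll_A(\log t)^{-A}$.*

*Proof.* It suffices to show that $|\mathcal E\cap(H,2H]|\ll_A H(\log H)^{-A}$ for every $A$ and all large $H$. Apply (H) with $\lambda=3\kappa/4$ and with $A+1$ in place of $A$. Put $\gamma_i=\frac32\cdot16^{i-1}$, and choose $X$ so that
$$X=HY,\qquad\text{where }\ \log Y=L^\lambda\sum_{i\le K_0}\gamma_i\ \text{ and }\ L=\log X.$$
Then $L\sim\log H$.

Let $h\in(H,2H]$. We claim that
$$\sum_{\substack{a\in\mathcal A\\X<2ah+\nu\le2X}}\Lambda^\flat(2ah+\nu)\gg YL^{-\lambda}.\tag4$$
Write $a=p_1a'$. Keep only those $a'=p_2\cdots p_{K_0}$ with $|\log p_i-\gamma_iL^\lambda|\le L^\lambda/(4K_0)$ for all $i\ge2$. These $a'$ have weight $\gg1$.

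For each such $a'$, the prime $p_1$ runs over an interval $(Q+O(1),2Q+O(1)]$ with $Q\asymp Y/a'$. This interval lies within the range allowed for $p_1$. An odd prime $p\le L^B$ divides $2p_1a'h+\nu$ for at most one reduced class of $p_1$ modulo $p$, and $2$ never divides it. By the fundamental lemma and the Bombieri–Vinogradov theorem, the sum over $p_1$ is
$$\gg\frac Q{\log Q}\prod_{2<p\le L^B}\frac{p-2}{p-1}\prod_{p\le L^B}\frac p{p-1}\gg\frac Y{a'L^\lambda},$$
uniformly in $h$ and $a'$. This proves (4).

Proper prime powers contribute $X^{1/2+o(1)}$ in total to (H). So (H) and (4) show that, for all but $O(HL^{-A})$ of our $h$, there are $\gg YL^{-1-\lambda}$ integers $2a\asymp Y$ with $2ah+\nu$ prime. Since $\kappa/2<\lambda<\kappa$, these $h$ lie outside $\mathcal E$ when $H$ is large. ∎

Fix an integer $Z$, large in terms of $\kappa$. A *$\nu$-chain from $h$* is a sequence $h=a_0,a_1,\dots,a_j$, with $j\ge0$ and $a_j\le Z$, such that
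$$a_i>Z\quad\text{and}\quad a_{i+1}\in\mathcal N_{(-1)^i\nu}(a_i)\qquad(0\le i<j).$$
Let $\mathcal C_\nu(h)$ be the set of products $a_1\cdots a_j$ over all such chains. Thus $\mathcal C_\nu(h)=\{1\}$ for $h\le Z$. Since $a_{i+1}\le a_i^{1/2}$, we always have $\mathcal C_\nu(h)\subseteq[1,h]$.

**Lemma 8.** *If $h>Z$ and $h\notin\mathcal E$, then $\operatorname{wt}\mathcal C_\nu(h)\ge(\log h)^{-3}$ for both signs $\nu$.*

*Proof.* We use induction on $h$. Put $\ell=\log h$. By Lemma 7, and because $Z$ is large,
$$\operatorname{wt}(\mathcal N_\nu(h)\setminus\mathcal E)\ge\tfrac12\ell^{-1-\kappa}.$$
Each $a$ in this set satisfies $\operatorname{wt}\mathcal C_{-\nu}(a)\ge\ell^{-3\kappa}$. This is trivial if $a\le Z$, and follows by induction otherwise. For $c\in\mathcal C_{-\nu}(a)$ we have $ac\in\mathcal C_\nu(h)$. Applying (3) to the pairs $(a,c)$, with $\log y=\ell^\kappa$, gives
$$\operatorname{wt}\mathcal C_\nu(h)\ge\tfrac1{64}\ell^{-2-12\kappa}\ge\ell^{-3}.\qquad∎$$

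## 6. Proof of Theorem 2

Put
$$L=\log x,\qquad y=e^{L^\kappa},\qquad U=y^{300},$$
$$\theta=\frac1{3\log3-2}=0.7717\ldots,\qquad z=e^{L^\theta},\qquad k=\lfloor3\theta\log L\rfloor.$$
The choice of $\theta$ gives $3\theta\log3=1+2\theta$, so
$$3^k\asymp L^{1+2\theta}.\tag5$$

We construct many $N$ for which some small multiples are values of $\phi$ and some are values of $\sigma$. A chain then makes the two multiples equal, and Theorem 1 adjusts their size.

### Step 1. A family of integers

Let $\mathcal M$ be the set of products of $k$ distinct primes from $(2U,z^{1/k}]$. Let $\mathcal F$ be the set of integers
$$N=mh_0h_1h_2\in(x/2U,\ x/U]$$
such that:

- $m\in\mathcal M$;
- $h_1\in(z,z^2]$ and $h_2\in(z^4,z^5]$ are primes;
- $h_0$ has no prime factor up to $z^5$.

The integer $N$ determines these four factors.

The primes in $(2U,z^{1/k}]$ have weight $\rho=(\theta-\kappa+o(1))\log L$. Repeated primes are negligible, so Stirling's formula gives
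$$\operatorname{wt}\mathcal M\sim\rho^k/k!=L^{3\theta(1-\log3)+O(\kappa)}=L^{\theta-1+O(\kappa)}.$$
Given $m,h_1,h_2$, the variable $h_0$ lies in a dyadic interval at height $x^{1-o(1)}$. By the fundamental lemma, its allowed values have weight $\asymp L^{-\theta}$. Hence
$$\operatorname{wt}\mathcal F\asymp L^{-\theta}\operatorname{wt}\mathcal M=L^{-1+O(\kappa)}.\tag6$$

### Step 2. Multiples in the range of each function

For $N\in\mathcal F$ and $\mathbf a=(a_0,a_1,a_2)\in[1,y]^3$, let $R_\nu(N,\mathbf a)$ count the factorizations $m=d_0d_1d_2$ such that
$$a_i\in\mathcal N_\nu(d_ih_i)\qquad(i=0,1,2).$$

By Lemma 7, the integers $N\le x$ with a divisor in $\mathcal E\cap(z,\infty)$ have weight $O_A(L^{-A})$ for every $A$. For every other $N\in\mathcal F$, (5) gives
$$\sum_{\mathbf a}\frac{R_\nu(N,\mathbf a)}{a_0a_1a_2}\ge3^k(L\cdot3L^\theta\cdot6L^\theta)^{-1-\kappa}\ge L^{-3\kappa}.\tag7$$

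For the second moment, fix $m$, $\mathbf a$ and two factorizations $\mathbf d,\mathbf d'$ of $m$. Put $r_i=1$ if $d_i=d_i'$, and $r_i=2$ otherwise. If both factorizations are counted, then $r_i$ distinct linear forms in $h_i$ take prime values.

Apply (S) first to $h_0$, and then on dyadic intervals to the primes $h_1$ and $h_2$. In each case $E/\phi(E)\ll\log L$. The triples $(h_0,h_1,h_2)$ in question therefore have weight at most
$$L^{-\theta-r_0-\theta r_1-\theta r_2+o(1)}.$$

There are three kinds of pairs $(\mathbf d,\mathbf d')$, since agreement in two places forces agreement in the third.

- There are $3^k$ pairs with $\mathbf d=\mathbf d'$.
- At most $3\cdot5^k$ pairs agree in exactly one place. Indeed, once that place is fixed, each prime of $m$ has $1+2^2$ possible positions.
- At most $9^k$ pairs agree nowhere.

Thus
$$\sum_{\mathbf d,\mathbf d'}L^{-r_0-\theta r_1-\theta r_2}\le3^kL^{-1-2\theta}+3\cdot5^kL^{-1-4\theta}+9^kL^{-2-4\theta}\ll1.$$
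Here we used (5) and the inequality $3\log(5/3)<2$. Summing over $m$ and $\mathbf a$, and using (6), we obtain
$$\sum_{N\in\mathcal F}\frac1N\sum_{\mathbf a}\frac{R_\nu(N,\mathbf a)^2}{a_0a_1a_2}\le L^{3\kappa+o(1)}\operatorname{wt}\mathcal F.$$

By Markov's inequality, there is a set $\mathcal F'\subseteq\mathcal F$ with $\operatorname{wt}\mathcal F'\sim\operatorname{wt}\mathcal F$ on which, for both signs, (7) holds and the last inner sum is at most $L^{4\kappa}$.

Fix $N\in\mathcal F'$. By Cauchy's inequality, the triples $\mathbf a$ with $R_\nu(N,\mathbf a)>0$ have weight at least $L^{-10\kappa}$. Let $\mathcal S_\nu$ be the set of their products. By (3) and the lower bound for $a_0$,
$$\operatorname{wt}\mathcal S_\nu\gg L^{-29\kappa},\qquad\mathcal S_\nu\subseteq[\exp(L^{\kappa/3}),\,y^3].\tag8$$

The three primes $a_id_ih_i+\nu$ exceed $z$ and lie in disjoint ranges. So for $a\in\mathcal S_+$ and $b\in\mathcal S_-$ we have
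$$Na=\phi(u_0),\qquad Nb=\sigma(v_0),\tag9$$
where every prime factor of $u_0v_0$ exceeds $z$.

### Step 3. Making the multiples equal

Put $C=Z!\,\phi(Z!)$. Consider the quadruples $(a,b,b',c)$ with
$$a\in\mathcal S_+,\quad b\in\mathcal S_-\setminus\mathcal E,\quad b'\in\mathcal N_+(b),\quad h:=Cab'\notin\mathcal E,\quad c\in\mathcal C_-(h).$$
All their entries, and $h$, are at most $y^7$.

These quadruples have weight at least $L^{-O(\kappa)}$. Indeed, by (8) and Lemma 7, the triples $(a,b,b')$ satisfying the first three conditions have weight at least $L^{-O(\kappa)}$. By (3) and Lemma 7, the pairs $(a,b')\in\mathcal S_+\times[1,y^3]$ with $Cab'\in\mathcal E$ have weight $O_A(L^{-A})$ for every $A$. So the fourth condition removes a negligible weight of triples. Lemma 8 then supplies weight $\gg L^{-3\kappa}$ for $c$.

For each quadruple, choose a $(-1)$-chain $h=a_0,\dots,a_j$ with $a_1\cdots a_j=c$. Define
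$$q=bb'+1,\qquad v_1=\prod_{\substack{0\le i<j\\i\text{ even}}}(a_ia_{i+1}-1),\qquad u_1=\prod_{\substack{0\le i<j\\i\text{ odd}}}(a_ia_{i+1}+1).$$
The number $q$ is prime. Each of $u_1,v_1$ is a product of distinct primes, because $a_ia_{i+1}$ decreases strictly. All these primes are at most $y^{11}$. The primes dividing $u_1$ exceed $Z$. Their logarithms are $O(L^{\kappa^2})$, so they are smaller than $q$.

Multiplying along the chain gives
$$\sigma(v_1)=hc/e_1,\qquad\phi(u_1)=c/e_2,\qquad\text{where }\{e_1,e_2\}=\{1,a_j\}.$$
Together with (9), this yields
$$\sigma(v_0v_1)=CNabb'c/e_1,\qquad\phi(u_0qu_1)=Nabb'c/e_2.$$

The number $g=Z!\,e_2/e_1$ is an integer with no prime factor above $Z$. Hence $\phi(Z!\,g)=\phi(Z!)\,g=Ce_2/e_1$, and $Z!\,g$ is coprime to $u_0qu_1$. Therefore
$$\phi(Z!\,g\,u_0qu_1)=\sigma(v_0v_1)=Ns,\qquad s=Cabb'c/e_1\le y^{17}.\tag{10}$$
Neither argument in (10) has a prime factor in $(y^{11},z]$.

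There are at most $Z$ possible values of $e_1$. Keep the one that carries the most weight, and apply (3). We conclude that the integers $s$ obtained in (10) form a set of weight at least $L^{-O(\kappa)}$.

### Step 4. Adjusting the size

For each such $s$, put $X=x/(Ns)$. Then $y^{283}\le X\le2U$. Theorem 1(ii) provides a set of common values $t\in(2^{-25}X,X]$ of weight at least $(\log X)^{-101}\gg L^{-101\kappa}$.

Their preimages are composed of primes in $(X^{1/13},X]\subseteq(y^{11},z]$. These preimages are therefore coprime to the arguments in (10). By multiplicativity, $Nst$ is a common value, and $Nst\le x$.

By (3), the distinct products $st$ have weight at least $L^{-O(\kappa)}$. Each exceeds $2^{-25}x/N$, so there are at least $(x/N)L^{-O(\kappa)}$ of them.

Finally, $st\le2U$, while every prime factor of $N$ exceeds $2U$. So $Nst$ determines $N$. Summing over $N\in\mathcal F'$ and using (6), we find
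$$V(x)\ge xL^{-O(\kappa)}\operatorname{wt}\mathcal F'\ge\frac x{(\log x)^{1+O(\kappa)}}$$
for all large $x$. Since $\kappa$ can be taken arbitrarily small, this and (1) prove Theorem 2. ∎
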